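\documentclass[10pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\PPP}{\mathfrak{P}}
\newcommand{\ii}{\mathfrak{i}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\vv}{\mathfrak{v}}
\newcommand{\MC}{\mathrm{MC}}
\newcommand{\Def}{\mathrm{Def}}
\newcommand{\Wh}{\mathrm{Wh}}
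\newcommand{\ev}{\mathrm{ev}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\lra}{\longrightarrow}

\title[The algebraization problem]{The algebraization problem for formal deformations of dg algebras and varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a smooth and proper dg algebra whose Hochschild complex has a non-algebraic Maurer-Cartan space: no versal deformation ring is the completion of an algebra of finite type. The example comes from a smooth complete rational variety of dimension seven whose Kuranishi space is not algebraic.
\end{abstract}

\maketitle

\section{Introduction}

We work over $\C$. Let $A_0$ be a dg algebra. Its shifted Hochschild complex $\Sigma\CC(A_0)$ is a dg Lie algebra, and for an Artin local algebra $(\Lambda,\mm)$ we put
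$$\MC(A_0;\Lambda)=\{\phi\in(\Sigma\CC(A_0)\otimes\mm)^1 \mid d\phi+\tfrac12[\phi,\phi]=0\}/\sim,$$
where $\sim$ is gauge equivalence. These are the curved $A_\infty$-deformations of $A_0$. Lowen and Van den Bergh \cite{LV2} showed that the curvature can be removed along formal arcs when $A_0$ is cohomologically bounded above. The solutions over $\C[[t]]$ then correspond to uncurved deformations of Morita equivalent dg algebras, taken up to torsion Morita equivalence. This supports the view that $\MC(A_0;-)$ is the local model for a moduli space of dg categories. Here we ask whether such a space can be algebraic.

Suppose that $A_0$ is smooth and proper. Its Hochschild cohomology is finite dimensional, so $\MC(A_0;-)$ has a hull $R$ in the sense of \cite{Sch}. We call a complete local ring \emph{algebraizable} if it is the completed local ring of a scheme of finite type at a closed point. An algebraic moduli space controlled by the Hochschild complex can only exist if $R$ is algebraizable, whether its points are dg algebras, curved algebras or anything else. By the \emph{algebraization problem} we mean the question whether $R$ always has this property. The same question can be asked about the hull of the deformation functor of a smooth complete variety.

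The problem concerns the base of the versal deformation only. The versal \emph{family} is already non-algebraic for a K3 surface, but there the base is smooth. Several facts point towards a positive answer. Smooth and proper dg algebras are defined over finitely generated rings \cite{To}. The hull of a variety is algebraizable if the versal family is effective \cite{Ar}, and also if the hull has an isolated singularity \cite{El}. The badly behaved deformation spaces constructed by Vakil \cite{Va} are all of finite type. Nevertheless, the answer is negative.

\begin{theorem}\label{thmintro}
There is a smooth and proper dg algebra $A_0$ such that no versal ring for $\MC(A_0;-)$ is algebraizable. Moreover, the Hochschild homology of $A_0$ is concentrated in degree zero, and its perfect derived category is an admissible subcategory of the derived category of a smooth projective rational variety.
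\end{theorem}

Passing to a smooth atlas, we obtain:

\begin{corollary}
For this $A_0$, there is no algebraic stack locally of finite type whose formal neighbourhood at a $\C$-point admits a formally smooth morphism to $\MC(A_0;-)$.
\end{corollary}

For a K3 surface, the non-algebraic deformations are detected by Hodge theory, through the group $H^2(\OO)=HH_{-2}$. In Theorem \ref{thmintro} there is no obstruction of this kind. We deduce the theorem from its commutative counterpart, which is stated more precisely as Theorem \ref{thmmain}.

\begin{theorem}\label{thmintro2}
There is a smooth complete rational variety $Y$ of dimension $7$ none of whose versal deformation rings is algebraizable. In particular, the Kuranishi space of the compact complex manifold $Y$ is not isomorphic to the germ of a scheme of finite type.
\end{theorem}

We know of no earlier example of either kind. The variety $Y$ is not projective, and we do not settle the problem for smooth projective varieties (see Remark \ref{remproj}).

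The proof compares two counts. We start from a twistor space $Z$ which is algebraic but has non-algebraic small deformations. Like $\PP^3$, it contains a four dimensional family of ``lines''. The lines meeting three given lines form a curve, and this sets up a local correspondence $z\mapsto g(z)$ between two of the three. In \S\ref{parlines} we show that if all these correspondences remained algebraic under deformation, then so would $Z$. Hence some $g$ is transcendental.

Now deform $Z$ together with the three lines and $m$ transversals. Each transversal adds one parameter to the deformation space, but it adds two algebraically independent functions $z_k$ and $g(z_k)$. For large $m$, there are more such functions than parameters. In \S\ref{parinc} we turn all these functions into cross-ratios of branches of the deformation space of a single variety $Y$. By the criterion of \S\ref{parrings}, that space cannot be algebraic.

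Several ingredients come from earlier work. Using cross-ratios to obstruct algebraicity of a singularity is Whitney's idea \cite{Wh}. Encoding equations by ruler constructions goes back to von Staudt and Mn\"ev \cite{Mn}, and Vakil \cite{Va} used incidence schemes and blow-ups to produce deformation spaces. The twistor spaces are due to LeBrun \cite{Le}, and their non-algebraic deformations to Campana \cite{Ca} and LeBrun and Poon \cite{LP}. What we add is the transcendence statement and the count which transfers non-algebraicity from the fibres of a family to its base. For other interpretations of $\MC(A_0;-)$, which are all formal and hence compatible with our result, see \cite{KL}, \cite{Lu}, \cite{BKP} and \cite{Leh}.

\section{Algebraizable rings}\label{parrings}

After fixing terminology in \S\ref{parversal}, we prove in \S\ref{parwhitney} a criterion for a ring not to be algebraizable. Its input is a ring together with too many algebraically independent elements.

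\subsection{Versal rings}\label{parversal}
A \emph{complete ring} is a complete noetherian local $\C$-algebra with residue field $\C$. A \emph{deformation problem} is a category cofibred in groupoids over the artinian complete rings. Set-valued functors are a special case.

A complete ring $R$ is \emph{versal} for a deformation problem $F$ if there is a formally smooth morphism $\Spf R\lra F$. It is then also versal for the functor of isomorphism classes in $F$. If this functor has a hull, its versal rings are precisely the power series rings in finitely many variables over the hull \cite{Sch}. This applies to the problem $\Def(Y)$ of deforming a smooth complete variety $Y$, and in this case the hull is also versal for $\Def(Y)$ itself. A power series ring over an algebraizable ring is algebraizable. Hence we have:

\begin{lemma}\label{lemversal}
Let $R$ be versal for $\Def(Y)$. If no power series ring over $R$ is algebraizable, then no versal ring for $\Def(Y)$, or for its functor of isomorphism classes, is algebraizable.
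\end{lemma}

\subsection{Whitney singularities}\label{parwhitney}
For a complete ring $R$ and $f_1,\dots,f_N\in R$, put
$$\Wh(R;f)=R[[x_1,y_1,\dots,x_N,y_N]]/\big(x_ky_k(x_k-y_k)(x_k-f_ky_k)\big)_{1\le k\le N}.$$

\begin{proposition}\label{propwhitney}
Let $\qq$ be a minimal prime of $R$. Suppose that $f_1,\dots,f_N$ are algebraically independent over $\C$ in $R/\qq$, and that $N>\dim R/\qq$. Then no power series ring over $\Wh(R;f)$ is algebraizable.
\end{proposition}

\begin{proof}
Put $R'=\Wh(R;f)[[s]]$ with $s=(s_1,\dots,s_a)$. Suppose that $R'=\widehat{A}$, where $A$ is the henselian local ring of a scheme of finite type at a closed point. The completion of an excellent henselian local domain is a domain \cite[18.9.2]{EGA}. So prime ideals of $A$ generate prime ideals of $R'$, and every minimal prime of $R'$ is extended from $A$. By flatness, extension of ideals commutes with finite intersections as well as with sums.

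Choose for every $k$ one of the four linear factors $\lambda_k$ of the $k$-th equation, and put
$$\PPP_\lambda=\qq R'+(\lambda_1,\dots,\lambda_N).$$
The quotient $R'/\PPP_\lambda$ is a power series ring in $N+a$ variables over $R/\qq$. Every prime of $R'$ contains a prime of this form, built from some minimal prime $\qq'$ of $R$. An inclusion between two such primes forces $\qq'=\qq$, and is then an equality for reasons of dimension. Hence the $\PPP_\lambda$ are minimal primes.

The sum of all the $\PPP_\lambda$ is the prime $\PPP=\qq R'+(x_1,y_1,\dots,x_N,y_N)$. It is therefore extended from a prime $\pp\subseteq A$. Let $\kappa\subseteq K$ be the fraction fields of $A/\pp\subseteq R'/\PPP=(R/\qq)[[s]]$. We claim that $f_k\in\kappa$ for all $k$.

Fix $k$. For $1\le j\le4$, let $\PPP_j$ be the sum of those $\PPP_\lambda$ in which $\lambda_k$ is the $j$-th factor. It is generated by $\qq$, this factor, and the $x_l,y_l$ with $l\ne k$. It is extended from an ideal $\pp_j\subseteq \pp$. Consider the vector space
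$$V=\pp/(\pp^2+\pp_1\cap\pp_2)\otimes_{A/\pp}\kappa.$$
Then $V\otimes_\kappa K=\PPP/(\PPP^2+\PPP_1\cap\PPP_2)\otimes K$ has basis $x_k,y_k$. The images of the $\pp_j$ span four lines in $V$, which over $K$ are spanned by $x_k$, $y_k$, $x_k-y_k$ and $x_k-f_ky_k$. They are distinct since $f_k\notin\C$. Their cross-ratio lies in $\kappa$, which proves the claim.

Let $\widehat{\Omega}$ denote modules of continuous differentials over $\C$. Since $R'/\PPP$ is the completion of $A/\pp$, we have
$$\Omega_{\kappa/\C}\otimes_\kappa K=\widehat{\Omega}_{R'/\PPP}\otimes K.$$
In characteristic zero, algebraically independent elements of $\kappa$ have linearly independent differentials. So $df_1,\dots,df_N$ are linearly independent in this space. But they come from $\widehat{\Omega}_{R/\qq}$, whose rank is $\dim R/\qq<N$. This is a contradiction.
\end{proof}

\section{Deformations of incidence data}\label{parinc}

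We now consider deformations of a variety together with points which are required to stay on given subvarieties. In \S\ref{parblow} we show that up to a smooth factor, such a problem is the deformation problem of a single variety. In \S\ref{pareq} we show that the construction $\Wh$ can be carried out within this class of problems.

\subsection{Incidence data and blow-ups}\label{parblow}
Let $W$ be a smooth complete variety of positive dimension.

\begin{definition}
An \emph{incidence datum} $\ii$ on $W$ consists of a finite family of points $(w_i)_{i\in I}$, a finite family of smooth connected closed subvarieties $(T_j\subsetneq W)_{j\in J}$, and a subset $E\subseteq I\times J$ such that $w_i\in T_j$ for $(i,j)\in E$.

A \emph{deformation} of $\ii$ over $\Lambda$ consists of a deformation $W_\Lambda$ of $W$, sections $w_{i,\Lambda}$ lifting the $w_i$, and flat closed subschemes $T_{j,\Lambda}$ lifting the $T_j$, such that $w_{i,\Lambda}\subseteq T_{j,\Lambda}$ for $(i,j)\in E$. We denote this deformation problem by $\Def(\ii)$.
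\end{definition}

Repetitions among the $w_i$ and among the $T_j$ are allowed. Coincidences and incidences which are not recorded in $E$ need not be preserved. We use two standard facts; for the second, compare \cite{Ho}.

\begin{lemma}\label{lemstd}
All varieties below are smooth and complete.
\begin{enumerate}
\item If $H^1(W,\OO)=H^1(P,\OO)=0$, then $\Def(W)\times\Def(P)\lra\Def(W\times P)$ is an equivalence. For connected closed $T\subseteq W$ and $L\subseteq P$, every flat deformation of $T\times L$ inside $W_\Lambda\times_\Lambda P_\Lambda$ is uniquely a product $T_\Lambda\times_\Lambda L_\Lambda$.
\item If all components of $S\subseteq X$ have codimension at least $2$, then blowing up is an equivalence from deformations of the pair $(X,S)$ to deformations of $\mathrm{Bl}_SX$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case it suffices to have bijections on infinitesimal automorphisms and on tangent spaces, and an injection on obstruction spaces. For (1) this follows from the K\"unneth formula, applied to tangent bundles and to normal bundles. For (2) it holds because the derived direct image of the tangent bundle of $\mathrm{Bl}_SX$ is the sheaf of vector fields on $X$ tangent to $S$.
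\end{proof}

\begin{proposition}\label{propblow}
Let $\ii$ be an incidence datum on $W$, with $H^1(W,\OO)=0$, and let $R$ be versal for $\Def(\ii)$. There is a smooth complete variety $Y$ such that a power series ring over $R$ is versal for $\Def(Y)$. It is obtained from the product of $W$ with a smooth rational surface by blowing up centres isomorphic to $T_j\times\PP^1$ or to $\PP^1$.
\end{proposition}

\begin{proof}
Choose distinct points $a_i\in\PP^1$ for $i\in I$, and distinct points $b_j\in\PP^1$ for $j\in J$. Let $P$ be the blow-up of $\PP^1\times\PP^1$ in the points $(a_i,b_j)$ with $(i,j)\notin E$. Let $F_i$ and $L_j$ be the strict transforms of $\{a_i\}\times\PP^1$ and $\PP^1\times\{b_j\}$. The only intersections among these curves are one transverse intersection of $F_i$ and $L_j$ for every $(i,j)\in E$.

Let $D$ be the sum of these curves, and let $\mathcal{P}$ be the problem of deforming $P$ together with all of them. Its obstruction space $H^2(P,T_P(-\log D))$ is dual to $H^0(P,\Omega^1_P(\log D)\otimes\omega_P)$. Restriction to the complement of the exceptional curves embeds the latter space into
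$$H^0\big(\PP^1\times\PP^1,\ \OO(|I|-4,-2)\oplus\OO(-2,|J|-4)\big)=0.$$
So $\mathcal{P}$ is unobstructed.

In $X=W\times P$, consider $S_j=T_j\times L_j$ and $C_i=\{w_i\}\times F_i$. The $S_j$ are pairwise disjoint, and so are the $C_i$. The scheme $C_i\cap S_j$ is a reduced point if $(i,j)\in E$, and is empty otherwise. By Lemma \ref{lemstd}(1), deformations of $X$, $S_j$ and $C_i$ are products. For $(i,j)\in E$ the intersection $F_{i,\Lambda}\cap L_{j,\Lambda}$ is a section, so
$$C_{i,\Lambda}\cap S_{j,\Lambda}\cong w_{i,\Lambda}\cap T_{j,\Lambda}.$$
This is a non-empty closed subscheme of $\Spec\Lambda$. It is flat if and only if $w_{i,\Lambda}\subseteq T_{j,\Lambda}$. Put $S=\bigcup S_j$. We have shown that $\Def(\ii)\times\mathcal{P}$ is the problem of deforming $(X,S,(C_i)_i)$ with all $C_{i,\Lambda}\cap S_\Lambda$ flat.

Let $X'=\mathrm{Bl}_SX$ and let $C'_i\cong C_i$ be the strict transforms. Fix a deformation $(X_\Lambda,S_\Lambda)$, with blow-up $X'_\Lambda$. A flat deformation $C'_{i,\Lambda}\subseteq X'_\Lambda$ maps isomorphically onto a deformation $C_{i,\Lambda}\subseteq X_\Lambda$. The scheme $C_{i,\Lambda}\cap S_\Lambda$ is the intersection of $C'_{i,\Lambda}$ with the exceptional divisor. This is a relative Cartier divisor, hence flat. Conversely, if $C_{i,\Lambda}\cap S_\Lambda$ is flat, it is a Cartier divisor on the smooth curve $C_{i,\Lambda}$. Then $C_{i,\Lambda}$ lifts uniquely to $X'_\Lambda$ by the universal property of the blow-up.

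Let $Y$ be the blow-up of $X'$ in $\bigcup C'_i$. Applying Lemma \ref{lemstd}(2) twice, we find $\Def(Y)\cong\Def(\ii)\times\mathcal{P}$.
\end{proof}

\subsection{Imposing equations}\label{pareq}
Let $Z$ be a smooth complete variety with $H^1(Z,\OO)=0$ and with hull $R_Z$. Take $W=Z\times\PP^2$, and fix affine coordinates $(\xi,\eta)$ on $\C^2\subseteq\PP^2$.

For an incidence datum $\ii$ on $W$, consider pairs consisting of a homomorphism $R_Z\lra\Lambda$ and a deformation of $\ii$ inside the induced scheme $Z_\Lambda\times\PP^2$. Local Hilbert functors are pro-representable and incidence is a closed condition, so these pairs are pro-represented by a complete ring $R(\ii)$. It is versal for $\Def(\ii)$, by Lemma \ref{lemstd}(1) and the rigidity of $\PP^2$. Every point $w_i$ which lies in $Z\times\C^2$ has an \emph{abscissa} $\xi(w_i)\in R(\ii)$.

\begin{proposition}\label{propeq}
Let $f_1,\dots,f_N\in R(\ii)$ be abscissae of points of $\ii$. There is an incidence datum $\ii'$ on $W$ such that a power series ring over $\Wh(R(\ii);f)$ is versal for $\Def(\ii')$. Its subvarieties are those of $\ii$, and products of $Z$ with lines in $\PP^2$.
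\end{proposition}

\begin{proof}
We enlarge $\ii$ in several steps. We represent a line $L\subseteq\PP^2$ by $Z\times L$, whose deformations are those of $L$ by Lemma \ref{lemstd}(1). We represent a point of $\PP^2$ by any point of $W$ above it. No condition will involve the $Z$-components of the new points, so these only contribute free variables.

First add four \emph{frame points}: $(0,0)$, $(1,1)$, and the points at infinity of the two axes. From now on we only consider deformations inside $Z_\Lambda\times\PP^2$ in which their images in $\PP^2$ are constant. Any deformation can be brought into this form by a unique projective transformation, so versality is not lost. Next add $2N$ unconstrained points above $(0,0)$. Their abscissae are free variables, which we call $x_k$ and $y_k$.

We may add the line joining two points which are distinct in $\PP^2$, or the intersection point of two distinct lines, together with the two defining incidences. The new line or point of $\PP^2$ is uniquely determined in every deformation. Such steps produce the axes, the diagonal, the line at infinity and the point at infinity $\delta$ of the diagonal. Using horizontal and vertical lines and the diagonal, we can exchange abscissae and ordinates, and form the point $(a,b)$ from abscissae $a$ and $b$. Furthermore:
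\begin{itemize}
\item the line joining $(0,0)$ to $(1,a)$ meets $\xi=b$ in $(b,ab)$;
\item the line joining $(b,0)$ to $\delta$ meets $\xi=a$ in $(a,a-b)$.
\end{itemize}
These steps are allowed for all values of $a$ and $b$. So we can construct points with abscissae $x_ky_k(x_k-y_k)(x_k-f_ky_k)$, while the ring remains a power series ring over $R(\ii)[[x_1,y_1,\dots,x_N,y_N]]$. Finally we require these $N$ points to lie on the line $\xi=0$.
\end{proof}

\section{Lines on deformed twistor spaces}\label{parlines}

This section provides the transcendental function on which the construction rests. We recall the relevant twistor spaces in \S\ref{partwistor}. In \S\ref{partrans} we use transversals to define local functions on their deformations, and in \S\ref{partransc} we show that one of these functions is transcendental along lines.

\subsection{Twistor spaces}\label{partwistor}
By a \emph{line} in a complex threefold we mean a smooth rational curve with normal bundle $\OO(1)^{\oplus2}$. The twistor space of a self-dual four-manifold is a complex threefold which is a differentiable $S^2$-bundle over that manifold \cite{AHS}. The fibres are lines, and we call them \emph{twistor fibres}. Recall that a compact complex threefold is \emph{Moishezon} if it has three algebraically independent meromorphic functions, or equivalently a big line bundle.

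\begin{theorem}[\cite{Le}, \cite{Ca}, \cite{LP}]\label{thmtwistor}
For $n$ sufficiently large, one of the Moishezon twistor spaces $Z$ constructed in \cite{Le} over the connected sum of $n$ copies of $\C\PP^2$ has arbitrarily small deformations which are not Moishezon.
\end{theorem}

We fix such a $Z$. In \cite{Le} it is obtained from the conic bundle $xy=z^2p_1\cdots p_n$ over $\PP^1\times\PP^1$. Here $x,y,z$ take values in $\OO(n-1,1)$, $\OO(1,n-1)$, $\OO$, and the $p_j$ have bidegree $(1,1)$. One takes a small resolution, and contracts each of the sections $x=z=0$ and $y=z=0$ to a curve.

Both operations are algebraic in the Zariski topology. The small resolution is locally obtained by blowing up divisors $x=p_j=0$. The open set $y\neq0$ is the total space of $\OO(-1,1-n)$, and is contracted onto the total space of $\OO(1-n)^{\oplus2}$ over $\PP^1$. The open set $x\ne0$ is similar. Thus $Z$ is a smooth complete rational variety.

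We also fix a proper holomorphic submersion $\pi:\ZZ\lra B$ onto a polydisc, with central fibre $Z$, such that non-Moishezon fibres $Z_t$ occur in every neighbourhood of $0$. (If the base provided by Theorem \ref{thmtwistor} is not smooth, pull back to a resolution.) We shrink $B$ whenever convenient.

The lines in the fibres of $\pi$ are unobstructed, and form a manifold which is smooth over $B$ of relative dimension $4$. Let $\MM$ be the manifold of parametrized lines $\gamma:\PP^1\lra Z_t$. Since $\gamma^*T_{Z_t}$ is globally generated, the evaluation map
$$\ev:\MM\times\PP^1\lra\ZZ$$
is a submersion. We write $z$ for the coordinate on $\PP^1$.

The lines in $Z$ form an algebraic space, locally of finite type \cite{Ar}. Choose a connected Zariski open subspace of finite type which contains the compact connected set of twistor fibres. Let $M\subseteq\MM$ be the space of all parametrizations of its members. This is a smooth irreducible algebraic space, and $\ev$ restricts to a smooth morphism $e:M\times\PP^1\lra Z$.

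\begin{lemma}\label{lemlines}
\begin{enumerate}
\item The fibres of $e$ over a dense Zariski open subset of $Z$ are connected.
\item If $U\subseteq Z$ is Zariski open and dense, every point of $Z$ lies on a line from $M$ which meets $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Over a dense Zariski open subset, the connected components of the fibres form a finite covering space. It is connected, because $M\times\PP^1$ is irreducible. For $p\in Z$, consider the pairs $(\gamma,z)$ such that $\gamma(z)=p$ and $\gamma$ parametrizes a twistor fibre. They form a connected set which varies continuously with $p$. So the covering has a section, and its degree is one.

(2) Let $N$ be the normal bundle of the twistor fibre through $p$. Then $N(-p)\cong\OO^{\oplus2}$. Hence the deformations of this line through $p$ are unobstructed, and they sweep out a set with non-empty interior.
\end{proof}

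For a connected locally closed subset $S$ of one of the manifolds $\ZZ$, $\MM$, $\MM\times\PP^1$, we write $K(S)$ for the ring of germs along $S$ of meromorphic functions \emph{on the ambient manifold}. By the identity theorem $K(S)$ is a field, and it embeds in $K(s)$ for every $s\in S$. Recall that a meromorphic germ which is killed by the vector fields along the fibres of a submersion is the pullback of a unique meromorphic germ.

\subsection{Transversals}\label{partrans}
Let $\gamma_1$ and $\gamma_2$ be parametrized lines in $Z$.

\begin{definition}\label{defrigid}
A \emph{transversal} is a quadruple $(\Gamma,u_1,u_2,p)$ consisting of a line $\Gamma$, numbers $u_i\in\C$ with $\gamma_i(u_i)\in\Gamma$, and a point $p\in\Gamma$. It is \emph{rigid} if the equations
$$\sigma(p)=0,\qquad \sigma(\gamma_i(u_i))=c_i\,\gamma_i'(u_i)\bmod T_\Gamma\quad(i=1,2)$$
have only the zero solution $(\sigma,c_1,c_2)\in H^0(\Gamma,N_\Gamma)\times\C^2$.
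\end{definition}

Extend $\gamma_1$ and $\gamma_2$ to sections $t\mapsto\gamma_{i,t}$ of $\MM\lra B$. Let $\VV$ be the complex space of transversals to $\gamma_{1,t}$ and $\gamma_{2,t}$ in the various fibres $Z_t$. It is locally defined by $6$ equations in a manifold of dimension $\dim B+4+2+3$, so its dimension is everywhere at least $\dim\ZZ$. At a rigid transversal, the projection $\VV\lra\ZZ$ to the point $p$ is injective on tangent spaces. It is therefore a local isomorphism. Thus $u_1$ and $u_2$ define holomorphic germs on $\ZZ$ at $p$. We call the germs obtained in this way \emph{transversal functions at $p$}.

Below, $d$ denotes the differential relative to $B$.

\begin{lemma}\label{lemfunctions}
There are a dense Zariski open set $U\subseteq Z$, a point $p\in U$ and elements $h_1,\dots,h_r\in K(U)$ such that:
\begin{enumerate}
\item the germ of every $h_k$ at $p$ is a polynomial in transversal functions at $p$;
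\item the $dh_k$ span a space of dimension $3$ over $K(p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma$ be a line, and write $N_\Gamma=\OO(1)\otimes\C^2$. For $q\in\Gamma$, the evaluation map $H^0(N_\Gamma(-q))\lra N_\Gamma(-q)|_q$ is bijective. So the tangent directions at $q$ of the lines through $q$ fill a neighbourhood of the direction of $\Gamma$.

Take three distinct points $p,p_1,p_2\in\Gamma$. By the above, there are lines $\gamma_i$ with $\gamma_i(0)=p_i$ whose tangent vectors give linearly independent normal directions $n_1,n_2\in\C^2$. A section of $N_\Gamma$ which vanishes at $p$ has constant direction in $\C^2$ and no other zero, unless it vanishes identically. Hence $(\Gamma,0,0,p)$ is rigid. A section which vanishes at $p_1$ and $p_2$ is zero. Hence the common kernel of $du_1$ and $du_2$ at $p$ is $T_p\Gamma$.

Repeat this with a second line through $p$ which has a different tangent direction. We obtain four transversal functions whose differentials span $T_p^*Z$. They also span at all points near $p$.

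The transversals in $Z$ to two fixed lines form an algebraic space, and the rigid ones form a Zariski open subspace which is \'etale over $Z$. For each of our two rigid transversals, choose a Zariski open neighbourhood of finite type in this subspace. Both neighbourhoods are finite \'etale over some dense Zariski open $U\subseteq Z$. Moving $p$ slightly, we may assume that $p\in U$.

For each of the four functions, form the elementary symmetric functions of its branches on the sheets of the corresponding covering. These are elements $h_k\in K(U)$ which satisfy (1). The four functions are algebraic over $\C(h_1,\dots,h_r)$, so their differentials lie in the span of the $dh_k$. This gives (2).
\end{proof}

\subsection{Transcendence along lines}\label{partransc}

\begin{proposition}\label{proptransc}
There are a point $(\gamma,z_0)\in M\times\C$ and a transversal function $u$ at $\gamma(z_0)$ such that the germ of $u\circ\ev$ at $(\gamma,z_0)$ is transcendental over the field $K(\gamma)(z)$.
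\end{proposition}

\begin{proof}
Suppose not. Take $U$, $p$ and the $h_k$ from Lemma \ref{lemfunctions}, and choose $(\gamma,z_0)\in M\times\C$ with $\gamma(z_0)=p$. Let $h$ be one of the $h_k$, and put $g=h\circ\ev$. The germ of $g$ at $(\gamma,z_0)$ is algebraic over $K(\gamma)(z)$. We will deduce that $h$ is algebraic over $K(Z)$.

\emph{Step 1: a global equation.} Put $Q=e^{-1}(U)\cap(M\times\C)$. Its image $M^\circ\subseteq M$ consists of the lines which meet $U$. Both sets are Zariski open, hence connected, and $g\in K(Q)$. The fibres of $Q\lra M^\circ$ are cofinite subsets of $\C$, so they are connected too. Therefore the field of constants of the derivation $\partial/\partial z$ on $K(Q)$ is $K(M^\circ)$. On the field of germs at $(\gamma,z_0)$, the field of constants is $K(\gamma)$.

Finitely many elements of a differential field are linearly dependent over the constants if and only if their Wronskian vanishes. So a finite set of monomials $z^ig^j$ is dependent over $K(\gamma)$ if and only if it is dependent over $K(M^\circ)$. It follows that $g$ is algebraic over $K(M^\circ)(z)$, of the same degree $D$ as over $K(\gamma)(z)$. Write its minimal equation as
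\begin{equation}\label{eqmin}
g^D+\varphi_{D-1}g^{D-1}+\dots+\varphi_0=0,\qquad \varphi_j\in K(M^\circ)(z)\subseteq K(M^\circ\times\PP^1).
\end{equation}

\emph{Step 2: the $\varphi_j$ are constant along the fibres of $\ev$.} The relative tangent sheaf of $\ev$ is a vector bundle on $\MM\times\PP^1$. Let $\Delta$ be a small polydisc around $\gamma$ in $\MM$. After a twist by a sufficiently ample line bundle from $\PP^1$, this bundle is generated by its sections over $\Delta\times\PP^1$. Near $(\gamma,z_0)$, it is thus generated by vector fields $\theta$ whose coefficients are holomorphic on $\Delta$ and polynomial in $z$.

Such a $\theta$ preserves $K(\gamma)(z)$ and kills $g$. Applying it to \eqref{eqmin} gives $\sum_{j<D}\theta(\varphi_j)g^j=0$, and so $\theta(\varphi_j)=0$ by minimality. Thus the differential of $\varphi_j$ along the fibres of $\ev$ vanishes near $(\gamma,z_0)$. By the identity theorem, it vanishes near the whole connected set $M^\circ\times\PP^1$.

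\emph{Step 3: descent.} Fix $j$. Near every $a\in M^\circ\times\PP^1$, the function $\varphi_j$ is the pullback of a germ $\psi_a\in K(e(a))$. This germ is locally constant as $a$ moves in a fibre of $e$.

Suppose that $e(a)=e(a')=q$. Represent $\psi_a$ and $\psi_{a'}$ on a common connected neighbourhood of $q$ in $\ZZ$. Since $e$ is open, every $q'\in Z$ close to $q$ has preimages close to $a$ and to $a'$. For general $q'$, the fibre of $M^\circ\times\PP^1$ over $q'$ is connected: by Lemma \ref{lemlines}(1) it is Zariski open in a smooth connected algebraic space. So the two representatives agree near $q'$ in $\ZZ$, and hence $\psi_a=\psi_{a'}$.

By Lemma \ref{lemlines}(2), the map $M^\circ\times\PP^1\lra Z$ is surjective. The germs therefore glue to an element of $K(Z)$. Now \eqref{eqmin} shows that $h$ is algebraic over $K(Z)$.

\emph{Step 4: conclusion.} By Lemma \ref{lemfunctions}(2), there are $\psi_1,\psi_2,\psi_3\in K(Z)$ with $d\psi_1\wedge d\psi_2\wedge d\psi_3\ne0$. Since $\pi$ is proper, they are meromorphic on $\ZZ$ after shrinking $B$. Let $\mathcal{L}$ be the line bundle of the sum of their polar divisors. For $t$ in a non-empty open subset of $B$, they restrict to algebraically independent functions on $Z_t$. For these $t$ and all $l\ge0$ we obtain
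$$h^0(Z_t,\mathcal{L}^{\otimes l})\ge\binom{l+3}{3}.$$
By Grauert's semicontinuity theorem, each of these inequalities defines a closed analytic subset of $B$. So they hold for all $t\in B$, and every $Z_t$ is Moishezon. This contradicts the choice of $\pi$.
\end{proof}

\section{The algebraization problem}\label{parmain}

We now combine the previous sections. The variety $Y$ is constructed in \S\ref{parvar}. In \S\ref{pardg} we identify its deformations with the Maurer-Cartan elements of a dg algebra.

\subsection{Deformations of varieties}\label{parvar}
Let $Z$ be the twistor space of \S\ref{partwistor}. Take $(\gamma,z_0)$ and $u$ as in Proposition \ref{proptransc}. We may assume that $u$ is the first of the two functions attached to a rigid transversal $(\Gamma,u_1,u_2,\gamma(z_0))$ to lines $\gamma_1,\gamma_2$. Put $\gamma_0=\gamma$ and $u_0=z_0$.

For $m\ge1$, define an incidence datum $\ii_m$ on $W=Z\times\PP^2$ as follows.
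\begin{itemize}
\item For $i=0,1,2$, it contains the curve $G_i\cong\PP^1$ which is the closure of $\{(\gamma_i(z),(z,0))\mid z\in\C\}$.
\item It contains $m$ copies $T_1,\dots,T_m$ of $\Gamma\times\PP^2$.
\item For $i=0,1,2$ and $1\le k\le m$, it contains the point $w_{ik}=(\gamma_i(u_i),(u_i,0))$, which is required to lie on $G_i$ and on $T_k$.
\end{itemize}

\begin{lemma}\label{lemcount}
There is a constant $c$ such that for all $m$:
\begin{enumerate}
\item $\dim R(\ii_m)\le c+m$;
\item the $2m$ abscissae $\xi(w_{0k})$, $\xi(w_{1k})$ are algebraically independent over $\C$ modulo some minimal prime of $R(\ii_m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $c=h^1(Z,T_Z)+\sum_{i=0}^2h^0(G_i,N_{G_i})$. Consider the tangent vectors to $\Spf R(\ii_m)$ along which $Z$, the three $G_i$ and the $m$ abscissae $\xi(w_{0k})$ are constant. They form a subspace of codimension at most $c+m$. We show that it is zero.

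Along such a vector, $w_{0k}$ is constant, because $\xi$ is a local coordinate on $G_0$. By Lemma \ref{lemstd}(1), the deformation of $T_k$ is given by a section $\sigma\in H^0(\Gamma,N_\Gamma)$. For $i=1,2$, the point $w_{ik}$ moves along $G_i$ with some speed $c_i$. The three incidences with $T_k$ are precisely the equations of Definition \ref{defrigid}. Hence $\sigma=0$ and $c_1=c_2=0$.

(2) Let $\Lambda$ be the completed local ring of $\MM\times\C^m$ at $(\gamma,z_0,\dots,z_0)$. Denote a point of this manifold by $(\mu,z_1,\dots,z_m)$, and its image in $B$ by $t$. To it we attach the fibre $Z_t$, the lines $\mu$, $\gamma_{1,t}$, $\gamma_{2,t}$, and the $m$ transversals through the points $\mu(z_k)$ provided by \S\ref{partrans}. This is an analytic deformation of $\ii_m$.

By GAGA for complete varieties it is algebraic over every artinian quotient of $\Lambda$. By versality of $R_Z$, it yields a homomorphism $R(\ii_m)\lra\Lambda$ with
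$$\xi(w_{0k})\longmapsto z_k,\qquad \xi(w_{1k})\longmapsto g(\mu,z_k),\qquad\text{where } g=u\circ\ev.$$

Put $K=K(\gamma)$. By Proposition \ref{proptransc}, the series $z^ig^j\in K[[z-z_0]]$ are linearly independent over $K$. The multiplication map
$$K[[z_1-z_0]]\otimes_K\dots\otimes_KK[[z_m-z_0]]\lra K[[z_1-z_0,\dots,z_m-z_0]]$$
is injective. So the $2m$ germs $z_k$, $g(\mu,z_k)$ are algebraically independent over $K$, and hence over $\C$. Since $\Lambda$ is a domain, the kernel of $R(\ii_m)\lra\Lambda$ contains a minimal prime. This prime has the required property.
\end{proof}

\begin{theorem}\label{thmmain}
There is a smooth complete rational variety $Y$ of dimension $7$ such that:
\begin{enumerate}
\item no versal deformation ring of $Y$ is algebraizable;
\item $H^0(Y,\wedge^2T_Y)=0$;
\item $H^q(Y,\Omega_Y^p)=0$ for $p\ne q$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $m>c$, and let $f_1,\dots,f_{2m}$ be the abscissae in Lemma \ref{lemcount}(2). By that lemma and Proposition \ref{propwhitney}, no power series ring over $\Wh(R(\ii_m);f)$ is algebraizable. By Propositions \ref{propeq} and \ref{propblow}, one of these power series rings is versal for a smooth complete variety $Y'$. This variety is birational to the product of $Z\times\PP^2$ with a rational surface, so it is rational of dimension $7$.

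Choose finitely many points of $Y'$ such that no non-zero bivector field vanishes at all of them, and let $Y$ be their blow-up. The differential of $Y\lra Y'$ has rank one along the exceptional divisors. So a bivector field on $Y$ descends to one on $Y'$ which vanishes at the chosen points. This proves (2). By Lemma \ref{lemstd}(2), blowing up points only adds free variables to a versal ring. Hence (1) follows from Lemma \ref{lemversal}.

For (3), recall that the Hodge decomposition holds for smooth complete varieties. The threefold $Z$ has no odd cohomology, being an $S^2$-bundle over a connected sum of copies of $\C\PP^2$. Since it is rational, $H^2(Z,\OO)=0$. By Hodge symmetry and duality, all its cohomology is of type $(p,p)$. This property passes to products, and to blow-ups along centres which have it. All centres used above are points or products of copies of $Z$, $\PP^1$ and $\PP^2$.
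\end{proof}

The completed local ring of the Kuranishi space of $Y$ is the hull of $\Def(Y)$. So Theorem \ref{thmintro2} follows.

\subsection{Deformations of dg algebras}\label{pardg}
Let $Y$ be a smooth complete variety. By \cite{BV}, the category $D_{\mathrm{Qch}}(Y)$ has a compact generator $G$. Put $A_0=\RHom(G,G)$. Its perfect derived category is $D^b(\mathrm{coh}\,Y)$, and $A_0$ is smooth and proper \cite{TV}.

\begin{proposition}\label{propdg}
If $H^0(Y,\wedge^2T_Y)=0$ and $H^2(Y,\OO)=0$, then $\MC(A_0;-)$ is isomorphic to the functor of isomorphism classes of deformations of $Y$.
\end{proposition}

\begin{proof}
Choose a finite affine open covering of $Y$ which is closed under intersections. Let $\uu=\uu(Y)$ be the linear category whose objects are its members, with $\uu(U,V)=\OO(U)$ if $U\subseteq V$ and $\uu(U,V)=0$ otherwise. By \cite[\S\S6--7]{LV1} and Morita invariance \cite{Ke}, the Hochschild complexes of $\uu$, of the dg derived category of coherent sheaves on $Y$, and of $A_0$ are isomorphic in the homotopy category of $B_\infty$-algebras. So they have the same Maurer-Cartan functor.

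Since $\uu$ is concentrated in degree zero, its Maurer-Cartan functor classifies the flat deformations of $\uu$ as a linear category with the same objects. A deformation $Y_\Lambda$ gives such a deformation $\uu(Y_\Lambda)$, and we construct the inverse.

Let $\vv$ be a deformation of $\uu$ over $(\Lambda,\mm)$, and put $A_U=\vv(U,U)$. For $U\subseteq V$, choose a lift $e_{UV}\in\vv(U,V)$ of $1$. It is a basis of $\vv(U,V)$ over $A_U$. The rule $a\,e_{UV}=e_{UV}\,\rho_{UV}(a)$ defines a homomorphism $\rho_{UV}:A_V\lra A_U$ which lifts restriction.

Suppose that all $A_U$ are commutative modulo an ideal $I\subseteq\Lambda$ with $\mm I=0$. Their commutators are then skew biderivations of $\OO(U)$ with values in $\OO(U)\otimes I$, and are compatible with restriction. They glue to an element of $H^0(Y,\wedge^2T_Y)\otimes I=0$. By induction on the length of $\Lambda$, all $A_U$ are commutative.

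Consequently the $\rho_{UV}$ do not depend on the choices and are transitive, and the $\Spec A_U$ glue to a deformation $Y_\Lambda$. Write $e_{VW}e_{UV}=e_{UW}c_{UVW}$. Then $c$ is a $2$-cocycle of the covering with values in the sheaf of groups $1+\mm\OO_{Y_\Lambda}$. This sheaf is an iterated extension of copies of $\OO_Y$, and $H^2(Y,\OO)=0$. So we can rescale the $e_{UV}$ to make $c=1$, which gives $\vv\cong\uu(Y_\Lambda)$. Applied to $\uu(Y_\Lambda)$, the construction returns $Y_\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmintro}]
Take $Y$ from Theorem \ref{thmmain}. By Proposition \ref{propdg}, no versal ring for $\MC(A_0;-)$ is algebraizable. By the Hochschild-Kostant-Rosenberg theorem,
$$HH_i(A_0)=\bigoplus_{p-q=i}H^q(Y,\Omega^p_Y),$$
which vanishes for $i\ne0$. By Chow's lemma and resolution of singularities, there is a birational morphism $\widetilde{Y}\lra Y$ with $\widetilde{Y}$ smooth and projective. Pullback along it is fully faithful and has both adjoints, so it embeds $D^b(\mathrm{coh}\,Y)$ as an admissible subcategory.
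\end{proof}

\begin{remark}\label{remproj}
The variety $Y$ cannot be projective. Since $H^2(Y,\OO)=0$, an ample line bundle would lift to the versal family. That family would then be effective, and the hull would be algebraizable by \cite{Ar}. Our argument depends on deformations which are not K\"ahler. It leaves open whether a smooth projective variety, necessarily with $H^2(\OO)\ne0$, can have a non-algebraic Kuranishi space.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ar}
M.~Artin, \emph{Algebraization of formal moduli. I}, Global Analysis (Papers in Honor of K.~Kodaira), Univ. Tokyo Press, 1969, pp.~21--71.

\bibitem{AHS}
M.~F. Atiyah, N.~J. Hitchin, and I.~M. Singer, \emph{Self-duality in four-dimensional Riemannian geometry}, Proc. Roy. Soc. London Ser. A \textbf{362} (1978), 425--461.

\bibitem{BKP}
A.~Blanc, L.~Katzarkov, and P.~Pandit, \emph{Generators in formal deformations of categories}, Compos. Math. \textbf{154} (2018), 2055--2089.

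\bibitem{BV}
A.~Bondal and M.~Van~den Bergh, \emph{Generators and representability of functors in commutative and noncommutative geometry}, Mosc. Math. J. \textbf{3} (2003), 1--36.

\bibitem{Ca}
F.~Campana, \emph{The class $\mathcal{C}$ is not stable by small deformations}, Math. Ann. \textbf{290} (1991), 19--30.

\bibitem{El}
R.~Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{6} (1973), 553--603.

\bibitem{EGA}
A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique. IV, Quatri\`eme partie}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{32} (1967).

\bibitem{Ho}
E.~Horikawa, \emph{On deformations of holomorphic maps. III}, Math. Ann. \textbf{222} (1976), 275--282.

\bibitem{Ke}
B.~Keller, \emph{Derived invariance of higher structures on the Hochschild complex}, preprint, 2003.

\bibitem{KL}
B.~Keller and W.~Lowen, \emph{On Hochschild cohomology and Morita deformations}, Int. Math. Res. Not. IMRN (2009), no.~17, 3221--3235.

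\bibitem{Le}
C.~LeBrun, \emph{Explicit self-dual metrics on $\C\PP_2\#\cdots\#\C\PP_2$}, J. Differential Geom. \textbf{34} (1991), 223--253.

\bibitem{LP}
C.~LeBrun and Y.~S. Poon, \emph{Twistors, K\"ahler manifolds, and bimeromorphic geometry. II}, J. Amer. Math. Soc. \textbf{5} (1992), 317--325.

\bibitem{Leh}
A.~Lehmann, \emph{Hochschild cohomology parametrizes curved Morita deformations}, arXiv:2406.04945.

\bibitem{LV1}
W.~Lowen and M.~Van~den Bergh, \emph{Hochschild cohomology of abelian categories and ringed spaces}, Adv. Math. \textbf{198} (2005), 172--221.

\bibitem{LV2}
W.~Lowen and M.~Van~den Bergh, \emph{The curvature problem for formal and infinitesimal deformations}, arXiv:1505.03698.

\bibitem{Lu}
J.~Lurie, \emph{Derived algebraic geometry X: Formal moduli problems}, preprint, 2011.

\bibitem{Mn}
N.~E. Mn\"ev, \emph{The universality theorems on the classification problem of configuration varieties and convex polytopes varieties}, Topology and Geometry, Rohlin Seminar, Lecture Notes in Math., vol. 1346, Springer, 1988, pp.~527--543.

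\bibitem{Sch}
M.~Schlessinger, \emph{Functors of Artin rings}, Trans. Amer. Math. Soc. \textbf{130} (1968), 208--222.

\bibitem{To}
B.~To\"en, \emph{Finitude homotopique des dg-alg\`ebres propres et lisses}, Proc. Lond. Math. Soc. (3) \textbf{98} (2009), 217--240.

\bibitem{TV}
B.~To\"en and M.~Vaqui\'e, \emph{Moduli of objects in dg-categories}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{40} (2007), 387--444.

\bibitem{Va}
R.~Vakil, \emph{Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent. Math. \textbf{164} (2006), 569--590.

\bibitem{Wh}
H.~Whitney, \emph{Local properties of analytic varieties}, Differential and Combinatorial Topology, Princeton Univ. Press, 1965, pp.~205--244.

\end{thebibliography}

\end{document}
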